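\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\Pr}{\mathop{\bf Pr\/}}
\newcommand{\E}{\mathop{\bf E\/}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\epsilon}
\newcommand{\pmo}{\{-1,1\}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\tO}{\widetilde O}
\newcommand{\Ind}[1]{{\bf 1}\!\left[#1\right]}
\newcommand{\pen}{\mathrm{pen}}
\newcommand{\Samp}{\mathrm{Samp}}
\newcommand{\Nis}{\mathrm{Nis}}
\newcommand{\calP}{\mathcal P}
\newcommand{\calF}{\mathcal F}
\newcommand{\calC}{\mathcal C}
\newcommand{\bs}[1]{\boldsymbol{#1}}

\begin{document}

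\title{Fooling Depth-Two Threshold Circuits of Superlinear Size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give an explicit pseudorandom generator that $\eps$-fools every threshold of $m$ halfspaces over $\pmo^n$, with arbitrary real weights in both layers, from a seed of length $m^{2/3}\cdot\polylog(n/\eps)$. Earlier generators saved no randomness once $m\ge n$, even for a majority of halfspaces. The new generator also fools threshold circuits of any depth with $m$ gates in the first layer and $m^{2/3}$ gates above it, and it extends to the Gaussian distribution and the solid cube.

For depth-two threshold circuits with $n^{3/2-\delta}$ gates, or with $n^{5/2-\delta}$ wires, we obtain seed length $n^{1-\Omega(\delta)}$ and error $2^{-n^{\Omega(\delta)}}$. The exponents $3/2$ and $5/2$ are those of the best lower bounds known for a function in $\mathsf P$, due to Kane and Williams. As a consequence we get average-case lower bounds at these sizes with exponentially small advantage.

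The main ingredients are a shrinkage theorem for many correlated halfspaces with exponentially small failure probability, a regularity lemma for linear forms on dense subsets of the cube, and a hybrid argument over a partition of the coordinates that depends on the input.
\end{abstract}

\section{Introduction}

A \emph{halfspace}, or \emph{threshold gate}, is a function $h(x)=\Ind{W\cdot x\ge\theta}$, where the vector $W$ and the number $\theta$ are real. Feeding $m$ halfspaces into one more gives a \emph{depth-two threshold circuit}, that is, a neural network with one hidden layer. Exponential lower bounds are known for this model when the weights are suitably restricted \cite{HMP93,FKL01}. With unrestricted weights, the best bounds for a function in $\mathsf P$ are $n^{3/2-o(1)}$ gates and $n^{5/2-o(1)}$ wires \cite{KW16}.

This paper asks whether such circuits can be fooled at the sizes for which lower bounds are known.

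\begin{definition}
A map $G:\zo^s\to\pmo^n$ \emph{$\eps$-fools} a class of functions $\pmo^n\to\zo$ if
\[
\bigl|\Pr[f(G(\bs u))=1]-\Pr[f(\bs x)=1]\bigr|\le\eps
\]
for each $f$ in the class, where $\bs u$ and $\bs x$ are uniform. We call $G$ a \emph{pseudorandom generator} (PRG) with \emph{seed length} $s$. It is \emph{explicit} if it runs in time $\poly(n,\log(1/\eps))$.
\end{definition}

Gopalan, O'Donnell, Wu and Zuckerman \cite{GOWZ10} constructed PRGs for functions of several halfspaces, and named threshold circuits as one reason to seek them. Their generator fools a threshold of $m$ halfspaces with a seed slightly more than linear in $m$. For arbitrary functions of $m$ halfspaces a linear seed is necessary, because the halfspaces may be $m$ of the coordinates. To go below it one has to use the fact that the top gate is a threshold.

\subsection{Previous work}

For one halfspace, a sequence of works \cite{DGJSV10,MZ13,GKM18} reached seed length $\log(n/\eps)$ up to doubly logarithmic factors. The seed length in \cite{GOWZ10} for monotone functions of $m$ halfspaces is $O((m\log(m/\eps)+\log n)\log(m/\eps))$. For intersections, O'Donnell, Servedio and Tan \cite{OST22}, following Harsha, Klivans and Meka \cite{HKM12}, achieved $\poly(\log m,1/\eps)\cdot\log n$.

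Other generators have seeds that are polynomial in $n$. Kabanets et al.\ \cite{KKLMO20} fool De Morgan formulas of subquadratic size with halfspaces at the leaves. Hatami, Hoza, Tal and Tell \cite{HHTT21} fool arbitrary functions of $n/\polylog(n)$ halfspaces, and depth-$D$ threshold circuits with $n^{1+2^{-O(D)}}$ wires. A generator of Servedio and Tan, described in \cite{HHTT21}, handles depth two with $n^{2-\delta}$ wires. To our knowledge, no generator with seed length $o(n)$ was known for a majority of $n$ halfspaces, or for depth-two circuits with $n^2$ wires.

\subsection{Recent related work}

Qin, Yao, Zhao and Zhou \cite{QYZZ26} fool $k$-out-of-$m$ thresholds of halfspaces with seed length roughly $\kappa^6\cdot\poly(\log m,1/\eps)\cdot\log n$, where $\kappa=\min(k,m-k+1)$. They ask what can be done for larger $\kappa$, and in particular for majority. Chen, Tal and Wang \cite{CTW26} proved a lower bound of $n^{5/2-\delta}$ gates for a function in $\mathsf{E^{NP}}$. They use an algorithm that inspects the circuit, rather than a PRG. Tomar \cite{Tom26} gives conditional exponential lower bounds when the top gate is a sum or a modular gate, and surveys the known bounds for a threshold top gate.

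\subsection{Our Results}

\subsubsection{Circuits with few gates}

Our generator handles a class that is larger than depth two.

\begin{definition}
An \emph{$(m,d)$-circuit} consists of halfspaces $h_1,\dots,h_m$ of the input, threshold gates $g_1,\dots,g_d$, where $g_i$ reads $h_1,\dots,h_m,g_1,\dots,g_{i-1}$, and an arbitrary function $F:\zo^d\to\zo$. It computes $F(g_1,\dots,g_d)$. All weights are arbitrary reals.
\end{definition}

A threshold of $m$ halfspaces has $d=1$. Wires from the inputs directly to the top gate can be allowed by adding $n$ to $m$. Any symmetric function of $m$ halfspaces has $d=O(\log m)$, since the binary digits of a sum can be computed by one gate each.

\begin{theorem}\label{thm:gates}
There is an explicit PRG that $\eps$-fools all $(m,d)$-circuits on $\pmo^n$ with seed length
\[
(m^{2/3}+d)\cdot\polylog(n/\eps).
\]
\end{theorem}

Thus circuits with $n^{3/2-\delta}$ gates are fooled with seed length $n^{1-2\delta/3}\polylog(n/\eps)$. Any exponent below $2/3$ would give a language in $\mathsf{NP}$ that needs $n^{3/2+\Omega(1)}$ gates in depth two, and we know of no such lower bound.

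\subsubsection{Circuits with few wires}

\begin{theorem}\label{thm:wires}
For every fixed $0<\delta\le1/2$ there is an explicit PRG that $\eps$-fools all depth-two threshold circuits with $n^{5/2-\delta}$ wires, with seed length $n^{1-\delta/10}\cdot\polylog(n/\eps)$.
\end{theorem}

\subsubsection{Consequences}

By enumerating seeds, the acceptance probability of a depth-two circuit can be estimated deterministically in time $\exp(m^{2/3}\polylog(n/\eps))$. The generator also covers the other two main distributions of \cite{GOWZ10}.

\begin{corollary}\label{cor:gauss}
Under the standard Gaussian distribution, and under the uniform distribution on $[-1,1]^n$, all $(m,d)$-circuits are $\eps$-fooled by a generator with seed length $(m^{2/3}+d)\polylog(mn/\eps)$ and running time $\poly(mn/\eps)$.
\end{corollary}

In the average-case bounds of \cite{KW16}, the circuit size falls polynomially with the advantage. We get an exponentially small advantage at nearly the full size, though for a less explicit function and a non-uniform distribution.

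\begin{corollary}\label{cor:hard}
For every $0<\delta\le1/2$ there are a constant $\beta>0$, a language $H\in\mathsf{NP}$ and polynomial-time samplable distributions on $\pmo^n$ such that the following holds for large $n$. No depth-two threshold circuit with $n^{3/2-\delta}$ gates, or with $n^{5/2-\delta}$ wires, agrees with $H$ with probability above $1/2+2^{-n^\beta}$. In particular, $H$ is not a majority of fewer than $2^{n^\beta-1}$ such circuits.
\end{corollary}

We do not improve the worst-case lower bounds for depth two, and we do not treat all the product distributions of \cite{GOWZ10}. A polylogarithmic seed for majorities of halfspaces remains open.

\paragraph{Notation:} Random variables are in boldface, logarithms are base two, and $\mu$ is the uniform measure on whichever cube is under discussion. The coordinatewise product is $\odot$. For $c\subseteq[n]$ we write $x=(y,z)$, where $z=x_c$ is the part in $c$ and $y$ is the rest. For a weight vector $W$, the corresponding partial sums are $W\cdot z$ and $W\cdot y$.

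\paragraph{Organization:} Section~\ref{sec:overview} outlines the proof, and Section~\ref{sec:tools} lists the known results we use. Sections~\ref{sec:reg}--\ref{sec:part} develop the structure of $m$ halfspaces under the uniform distribution. Section~\ref{sec:gen} defines the generator and Section~\ref{sec:analysis} proves Theorem~\ref{thm:gates}. Section~\ref{sec:wires} proves Theorem~\ref{thm:wires}, and Section~\ref{sec:apps} proves the corollaries.

\section{Overview of the main results}\label{sec:overview}

\subsection{Shrinkage and recycling}

Split the coordinates into $L$ blocks and fix all but one block at random. A halfspace with weights of similar size stays undecided with probability about $1/\sqrt L$. This is the Littlewood--Offord argument behind \cite{KW16,CSS18}. The decided halfspaces only move the threshold of the top gate, so the restricted circuit typically has a description of about $m/\sqrt L$ bits.

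Impagliazzo, Meka and Zuckerman \cite{IMZ19}, building on \cite{NZ96}, showed how to use short descriptions. All blocks are filled by a sampler from one shared random string, which is longer than the description, and each block has a short seed of its own. The cost would be $m/\sqrt L+L$, which is $m^{2/3}$ for the best $L$.

Their argument treats the blocks one at a time, so it needs the description to be short with probability $1-\eps/L$. This is false for two reasons. First, the gates may be correlated. If they are all small perturbations of one linear form, then with probability $1/\sqrt L$ they are all undecided. Second, one block may hold the dominant coordinates of many gates.

\subsection{Pinning}

To handle correlation we \emph{pin} a few gates: we condition on the partial sum of each pinned gate in each block. The blocks stay independent, so the Littlewood--Offord bound applies again. If too many gates are close to their thresholds, we pin a random one of them. Each repetition halves the probability of needing another (Section~\ref{sec:pin}). The idea of lowering the failure probability of a restriction by querying a few threshold functions appears in \cite{HHTT21}, with a different proof.

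After pinning, a block is uniform on a dense subset of its cube, and linear forms may have heavy tails there. Section~\ref{sec:reg} cuts any dense subset into a few \emph{tiles}, on each of which every form varies by little more than its typical fluctuation.

\subsection{A partition that depends on the input}

We apply pinning at each dyadic scale. At every scale fewer than $L$ blocks remain crowded with undecided gates. Splitting the crowded blocks gives a partition into $O(L\log n)$ blocks, all with short descriptions. The generator has one layer for each scale, so it does not need to know this partition.

The partition depends on the input, and it takes too many values for a union bound against the error of the sampler. We therefore choose it by a rule with two properties (Section~\ref{sec:part}). The rule can be checked in small space, so Nisan's generator fools it with extremely small error. Also, changing the input within one of its blocks leads to few different partitions. The second property turns the additive error of the sampler into a relative error, and relative errors can be summed over all partitions.

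\section{Tools and parameters}\label{sec:tools}

\begin{fact}[\cite{DDFS14}]\label{fact:weights}
For $0<\delta\le1/2$, every halfspace on $\pmo^n$ agrees on a $1-\delta$ fraction of inputs with a halfspace whose weights are integers of magnitude at most $\sqrt n\,(1/\delta)^{O(\log^2(1/\delta))}$.
\end{fact}

\begin{fact}[Kolmogorov--Rogozin \cite{Rog61}]\label{fact:KR}
Let $\mathcal Q(\bs\xi,t)=\sup_a\Pr[a\le\bs\xi\le a+t]$. For independent real random variables $\bs\xi_i$ and $t>0$,
\[
\mathcal Q\Bigl(\sum_i\bs\xi_i,t\Bigr)\le O(1)\cdot\Bigl(\sum_i\bigl(1-\mathcal Q(\bs\xi_i,t)\bigr)\Bigr)^{-1/2}.
\]
\end{fact}

\begin{fact}[{\cite[Corollary 2.4]{RV13}}]\label{fact:ball}
If $P$ is an orthogonal projection of rank $k$ and $\bs z$ is a uniform sign vector, then $\Pr[\|P\bs z-a\|<\sqrt k/2]\le2e^{-\Omega(k)}$ for every vector $a$.
\end{fact}

A function has \emph{space $s$} if it is determined by the final state of a read-once branching program of width $2^s$ that reads the variables in their natural order.

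\begin{fact}[\cite{Nis92}]\label{fact:nisan}
For $s\ge\log n$ there is an explicit map $\Nis:\zo^{s'}\to\pmo^n$, with $s\le s'=O(s\log n)$, that preserves the expectation of every $[0,1]$-valued function of space $s$ to within $2^{-s}$.
\end{fact}

\begin{fact}[\cite{Zuc97,GUV09}]\label{fact:samp}
For all $s'$ and $\eta>0$ there is an explicit map $\Samp:\zo^{4s'}\times\zo^{O(\log(s'/\eta))}\to\zo^{s'}$ with the following property. For every $Z\subseteq\zo^{s'}$, all but a $2^{-s'}$ fraction of strings $X$ satisfy $\Pr_{\bs Y}[\Samp(X,\bs Y)\in Z]\ge\mu(Z)-\eta$.
\end{fact}

(Take the extractor of \cite{GUV09} for min-entropy $2s'$. Fewer than $2^{2s'}$ strings $X$ can violate the inequality.)

\paragraph{Parameters.} Until the end of Section~\ref{sec:analysis}, $L\le n$ are powers of two and
\[
m\le L^{3/2}.
\]
Let $\Lambda=\lceil\log(n/\eps)\rceil$. By decreasing $\eps$ we may assume that $\eps\le1/2$ and that $\Lambda$ exceeds a large constant. The notation $\tO(\cdot)$ hides fixed powers of $\Lambda$. A set is \emph{simple} if its indicator has space $\tO(L)$. For a large integer constant $C$, put
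\begin{gather*}
r=4\Lambda,\qquad B=C\Lambda^3,\qquad I=3rB,\qquad k=2CI,\qquad \gamma=\frac1{2k},\qquad A=\frac{CB}{\sqrt\gamma},\\
T=6rA,\qquad K=T^5,\qquad N=4KTL,\qquad \rho=2^{-K^{3/2}},\qquad \eta=\rho^2 .
\end{gather*}
So $K$ and $\log(1/\eta)$ are $\tO(1)$, while $N=\tO(L)$. Also $K<2^B$.

We fix affine forms $\ell_j(x)=W_j\cdot x-\theta_j$ for $j\in[m]$, and set $h_j=\Ind{\ell_j>0}$. We assume that the forms are \emph{admissible}: their coefficients are integers, $\|W_j\|_1+|\theta_j|<2^B$, and no $\ell_j$ vanishes on $\pmo^n$. Lemma~\ref{lem:round} will remove this assumption. We refer to the indices $j$ as \emph{gates}.

A \emph{cell} is a dyadic interval of $[n]$ of length at most $n/L$. The cells of one length form a \emph{level}. The top level has $L$ cells and the bottom level consists of singletons. There are at most $\Lambda$ levels and fewer than $2n$ cells.

\section{A regularity lemma for linear forms on dense sets}\label{sec:reg}

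\begin{definition}
Let $c$ be a cell and let $S\subseteq\pmo^c$ be nonempty. The \emph{spread} $\sigma_j(S)$ is the least $\sigma\in\{0,1,2,4,8,\dots\}$ such that some closed interval of length $\sigma$ contains $W_j\cdot z$ for at least a $1-\gamma$ fraction of $z\in S$.
\end{definition}

The spread allows each gate a $\gamma$ fraction of exceptions, and $\gamma$ may be much larger than $1/m$. The next lemma removes almost all the exceptions at once by fixing a few more forms.

\begin{lemma}\label{lem:reg}
Suppose $\mu(S)\ge2^{-I}$. Then there are a set $J'$ of at most $2Bk$ gates and simple sets $Z_1,\dots,Z_m\subseteq\pmo^c$, each of measure at most $\eta/m$, with the following property. If $z,z'\notin\bigcup_jZ_j$ and $W_i\cdot z=W_i\cdot z'$ for all $i\in J'$, then
\begin{equation}\label{eq:tile}
|W_j\cdot z-W_j\cdot z'|\le K\sigma_j(S)\qquad\text{for all }j\in[m].
\end{equation}
\end{lemma}

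\begin{proof}
Let $V_j$ be the restriction of $W_j$ to $c$, divided by $\max(\sigma_j(S),2^{-B})$. Then $\|V_j\|\le2^{2B}$, and there is $a_j$ such that $|V_j\cdot z-a_j|\le1$ for a $1-\gamma$ fraction of $z\in S$. Repeatedly pick the vector $V_j$ that is farthest from the span of those already picked, as long as its distance exceeds $16$. These distances do not increase.

Suppose that $2Bk$ vectors are picked. Then $k$ consecutive picks have distances in $[\tau,2\tau]$ for some $\tau\ge16$. Let $M$ be the matrix with these $k$ rows. Let $M'$ be obtained by projecting the rows orthogonally to all earlier picks. By the greedy rule, every row of $M'$ has length at most $2\tau$. By Gram--Schmidt, $\det(M'M'^{\top})\ge\tau^{2k}$. So the eigenvalues of $M'M'^\top/\tau^2$ have sum at most $4k$ and product at least $1$. The largest $k/2$ of them have product at most $8^{k/2}$. Hence the other $k/2$ have product at least $8^{-k/2}$, and each of the largest $k/2$ is at least $1/8$. Since $MM^\top\succeq M'M'^\top$, the matrix $M$ has $k/2$ singular values that are at least $\tau/\sqrt8>4$.

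Let $a$ list the numbers $a_j$ for the rows of $M$. Since $k\gamma=1/2$, at least half of $S$ satisfies $\|Mz-a\|\le\sqrt k$. Let $P$ be the projection onto the top $k/2$ right singular vectors of $M$. For these $z$, the vector $Pz$ lies in a fixed ball of radius $\sqrt k/4<\sqrt{k/2}/2$. Fact~\ref{fact:ball} gives $2^{-I-1}\le2e^{-\Omega(k)}$, which is false for large $C$.

So the set $J'$ of picked gates has size less than $2Bk$. Write each $V_j$ as a combination of the picked vectors plus a remainder $R_j$ with $\|R_j\|\le16$. Let $Z_j=\{z:|R_j\cdot z|>K/2\}$. By Hoeffding's inequality, $\mu(Z_j)\le2e^{-K^2/2048}\le\eta/m$. Membership in $Z_j$ is determined by the integers $W_i\cdot z$ for $i\in J'\cup\{j\}$, so $Z_j$ is simple. For $z,z'$ as in the statement we have $|V_j\cdot(z-z')|\le K$. This is \eqref{eq:tile} when $\sigma_j(S)>0$. When $\sigma_j(S)=0$, the integer $W_j\cdot(z-z')$ has magnitude at most $K2^{-B}<1$, so it is zero.
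\end{proof}

Let $J$ be a set of at most $r$ gates. The \emph{$J$-label} of $z\in\pmo^c$ is the tuple $(W_j\cd z)_{j\in J}$ if $|c|>1$, and is $z$ itself if $|c|=1$. The points with a given label form a \emph{$J$-piece} of $c$. For each $J$-piece $S$ with $\mu(S)\ge2^{-I}$, apply Lemma~\ref{lem:reg}, remove $\bigcup_jZ_j$ from $S$, and divide the rest according to the values $(W_i\cdot z)_{i\in J'}$. The resulting sets are the \emph{$J$-tiles} of $c$. They are disjoint, \eqref{eq:tile} holds within each of them, and there are at most $2^{(r+2Bk)(B+1)}\le2^{T^2}$ of them.

\begin{corollary}\label{cor:tiles}
For every cell $c$, all but a $2\cdot2^{-r}$ fraction of $z\in\pmo^c$ lie in a $J$-tile for every $J$ of size at most $r$.
\end{corollary}

\begin{proof}
There are at most $(m+1)^r2^{r(B+1)}\le2^{I-r}$ pairs consisting of a set $J$ and a $J$-piece. In each piece the points outside all tiles have measure at most $2^{-I}+\eta\le2\cdot2^{-I}$.
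\end{proof}

\section{Shrinkage with high probability}\label{sec:pin}

Fix a level. For a cell $c$ of this level, let $\sigma^J_{j,c}(x)$ be the spread of gate $j$ on the $J$-piece that contains $x_c$. Define
\[
\phi^J_{j,c}(x)=\min\Bigl(1,\frac{\sigma^J_{j,c}(x)}{|\ell_j(x)|}\Bigr),\qquad \Phi^J_c(x)=\sum_{j=1}^m\phi^J_{j,c}(x).
\]
The \emph{load} $\Phi^J_c$ is a soft count of the gates that the cell can change. Let $\psi^J_j(x)$ be the sum of the $L$ largest values of $\phi^J_{j,c}(x)$ over the cells $c$ of the level.

\begin{lemma}\label{lem:LO}
Condition a uniform $\bs x$ on any values of the $J$-labels of all the cells in the level. Then $\E[\sum_j\psi^J_j(\bs x)]\le AL^2/2$.
\end{lemma}

\begin{proof}
Under the conditioning, the parts $\bs x_c$ are independent and uniform on their pieces, and the spreads are constants. Fix $j$, and let $\sigma$ be the $i$-th largest of its spreads. Suppose $\sigma>0$. By the minimality in the definition of spread, and by integrality when the spread is $1$, there are $i$ cells with $\mathcal Q(W_j\cdot\bs x_c,\sigma/2)<1-\gamma$. Fact~\ref{fact:KR} gives $\mathcal Q(\ell_j(\bs x),\sigma/2)=O(1/\sqrt{\gamma i})$. Covering $(-2^B,2^B)$ by intervals of length $\sigma/2$, we get
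\[
\E\Bigl[\min\Bigl(1,\frac\sigma{|\ell_j(\bs x)|}\Bigr)\Bigr]\le O\Bigl(\frac1{\sqrt{\gamma i}}\Bigr)\Bigl(1+\sum_{t=1}^{2^{B+1}}\frac2t\Bigr)=O\Bigl(\frac B{\sqrt{\gamma i}}\Bigr).
\]
This also holds when $\sigma=0$. Summing over $i\le L$ gives $\E[\psi_j^J]=O(B\sqrt{L/\gamma})$. Finally, $m\sqrt L\le L^2$.
\end{proof}

The \emph{pinning procedure} for the level uses independent uniform numbers $\bs\zeta_{a,j}\in[0,1]$, for $a\in[r]$ and $j\in[m]$. It starts with an empty list $J$. In round $a$, gate $j$ \emph{fires} if
\[
\bs\zeta_{a,j}<\psi_j^J(x)/(AL^2).
\]
If no gate fires, the procedure outputs $J$. Otherwise it appends the least firing gate to $J$. It \emph{fails} if it has produced no output after $r$ rounds.

\begin{theorem}\label{thm:pin}
Except with probability $2^{-r}+re^{-r}$ over $\bs x$ and $\bs\zeta$, the procedure outputs a list $J$ for which fewer than $L$ cells of the level have load $\Phi_c^J(\bs x)>rAL$.
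\end{theorem}

\begin{proof}
For a sequence $j_1,\dots,j_r$ of gates, write $J_a=\{j_1,\dots,j_a\}$. The probability of failure is at most
\[
\sum_{j_1,\dots,j_r}\E\Bigl[\prod_{a=1}^r\frac{\psi_{j_a}^{J_{a-1}}(\bs x)}{AL^2}\Bigr].
\]
The $J_{r-1}$-labels of the cells determine $\ell_{j_a}(\bs x)$ and the $J_{a-1}$-pieces for every $a<r$. So they determine the first $r-1$ factors. Condition on these labels and sum over $j_r$. By Lemma~\ref{lem:LO}, the last factor contributes at most $1/2$. Repeating this step bounds the whole sum by $2^{-r}$.

In a round with $\sum_j\psi^J_j>rAL^2$, the probability that no gate fires is at most $e^{-r}$. So, except with probability $re^{-r}$, any output satisfies $\sum_j\psi^J_j\le rAL^2$. The loads of any $L$ cells add up to at most $\sum_j\psi_j^J$, and the claim follows.
\end{proof}

\section{A stable partition}\label{sec:part}

\subsection{The partition rule}

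Given $x$, run the pinning procedure at each level $\lambda$, with independent numbers $\bs\zeta$, and call its output $J_\lambda$. For a cell $c$ of level $\lambda$, we write $\sigma_{j,c}$, $\phi_{j,c}$ and $\Phi_c$ for the quantities defined with $J=J_\lambda$. The labels and tiles of $c$ will also refer to $J_\lambda$.

We estimate the loads from a sample of gates, after a randomly shifted rounding in the style of Saks and Zhou \cite{SZ99}. Let $\bs Q$ contain each gate independently with probability $1/L$. Let $\bs\alpha_1,\dots,\bs\alpha_m$ be independent and uniform in $[0,1)$. Let $u_j(x)$ be the largest element of the grid $\{2^{\bs\alpha_j+i}:i\in\Z\}$ that is at most $|\ell_j(x)|$. A cell is \emph{crowded} if
\[
\sum_{j\in\bs Q}\min\bigl(1,\sigma_{j,c}(x)/u_j(x)\bigr)>T .
\]
Singletons have all spreads zero, so they are never crowded.

Now \emph{visit} the $L$ top cells, and whenever a visited cell is crowded, visit its two halves. The visited cells that are not crowded form a partition $\calP$ of $[n]$. The rule \emph{fails} if one of the pinning procedures fails, or if more than $2L$ cells are visited at some level. Otherwise its \emph{outcome} is $\pi=((J_\lambda)_\lambda,\calP)$. There are $2^{\tO(L)}$ possible outcomes.

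We call $\bs\zeta,\bs Q,\bs\alpha$ the \emph{coins}. They occur only in the analysis. For fixed coins, let $E_\pi$ be the set of inputs with outcome $\pi$. These sets are disjoint. For $c\in\calP$ and an assignment $y$ outside $c$, the \emph{fiber} of $E_\pi$ over $y$ is $E_\pi^y=\{z\in\pmo^c:(y,z)\in E_\pi\}$.

Since $\psi_j^J\le L$, a gate can fire only if one of its numbers $\bs\zeta$ is below $1/L$. Let $Q^*$ consist of all such gates together with $\bs Q$. Then $\E[|Q^*|]\le(r\Lambda+1)m/L=\tO(L)$.

\begin{lemma}\label{lem:digest}
Fix coins with $|Q^*|=\tO(L)$, an outcome $\pi$, and a cell $c\in\calP$. Every fiber $E_\pi^y$ is simple. There is a function of $y$ of space $\tO(L)$, the \emph{digest}, that determines $E^y_\pi$.
\end{lemma}

\begin{proof}
With $\pi$ fixed, the following data determine whether $x\in E_\pi$:
\begin{enumerate}
\item the values $\ell_j(x)$ for $j\in Q^*$;
\item for each level $\lambda$, prefix $J$ of $J_\lambda$, gate $j\in Q^*$ and possible spread $\sigma$, the number of cells $c'$ of level $\lambda$ with $\sigma^J_{j,c'}(x)=\sigma$;
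\item the labels of the cells that are visited in $\pi$.
\end{enumerate}
Indeed, the first two items determine $\psi^J_j$ for $j\in Q^*$, and hence whether each pinning procedure outputs $J_\lambda$. The first and third determine which of the cells visited in $\pi$ are crowded. There are at most $2L\Lambda$ such cells, so the data occupy $\tO(L)$ bits.

The data can be computed in one pass. Keep running sums, including the partial label of the current cell at each level, and update the counters in item 2 whenever a cell ends. Fixing $y$ in this program shows that $E^y_\pi$ is simple.

For the digest, keep the sums $W_j\cdot y$ for $j\in Q^*$, the data in items 2 and 3 for the cells disjoint from $c$, and the contribution of $y$ to the label of each cell that strictly contains $c$. Together with $z$, these determine all the data.
\end{proof}

\subsection{Most inputs are good for their partition}

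Let $c\in\calP$ and $x=(y,z)\in E_\pi$. Call gate $j$ \emph{near} if $|\ell_j(x)|\le K\sigma_{j,c}(x)$, and let $n_c(x)$ be the number of near gates. If $z$ lies in a tile $\Theta$, then by \eqref{eq:tile} every gate that is not near has $h_j$ constant on $\{y\}\times\Theta$. Define the \emph{penalty}
\[
\pen_{\pi,c}(x)=\Ind{z\text{ lies in no tile}}+\Ind{\mu(E_\pi^y)<\rho}+\bigl(n_c(x)/N\bigr)^r ,
\]
and set it to zero outside $E_\pi$.

\begin{theorem}\label{thm:part}
The coins can be fixed so that $|Q^*|=\tO(L)$ and, for uniform $\bs x$,
\begin{equation}\label{eq:part}
\Pr[\text{the rule fails on }\bs x]+\sum_\pi\sum_{c\in\calP}\E[\pen_{\pi,c}(\bs x)]\le\eps .
\end{equation}
\end{theorem}

\begin{proof}
We show that the left side has expectation $O((n+r\Lambda)2^{-r})\le\eps/4$ over the coins. Markov's inequality, applied to it and to $|Q^*|$, then gives the theorem.

First fix $x$ and $\bs\zeta$, and suppose that the pinning procedures succeed. This fixes the numbers $\phi_{j,c}$, while $\bs Q$ and $\bs\alpha$ are still random. The sum that defines crowdedness lies between $\sum_{j\in\bs Q}\phi_{j,c}$ and twice that. On $[0,1]$ we have $e^\phi-1\le2\phi$ and $1-e^{-\phi}\ge\phi/2$. So exponential moments give
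\begin{equation}\label{eq:chernoff}
\Pr[c\text{ is crowded}]\le e^{-T/2+2\Phi_c/L},\qquad \Pr[c\text{ is not crowded}]\le e^{T-\Phi_c/(2L)} .
\end{equation}

\emph{Failure.} By \eqref{eq:chernoff}, a cell with $\Phi_c\le rAL$ is crowded with probability at most $e^{-r}$. By Theorem~\ref{thm:pin}, except with probability $O((n+r\Lambda)2^{-r})$, all the pinning procedures succeed and every level has fewer than $L$ crowded cells. In that case the rule does not fail.

It remains to show that each of the fewer than $2n$ cells $c$ contributes $O(2^{-r})$ to the expected penalty. Corollary~\ref{cor:tiles} handles the first term of the penalty.

\emph{Near gates.} Each near gate has $\phi_{j,c}\ge1/K$. With $t=\Phi_c/L$, this gives $n_c/N\le t/(4T)$. A cell of $\calP$ is not crowded, so by \eqref{eq:chernoff} the third term contributes at most
\[
\max_{t\ge0}\ \min(1,e^{T-t/2})\Bigl(\frac t{4T}\Bigr)^r=2^{-r}.
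\]
The maximum is at $t=2T$, because $t^re^{-t/2}$ decreases for $t\ge2r$ and $T\ge r$.

\emph{Light fibers.} Call a gate $j\in\bs Q$ \emph{unstable} if its grid has a point within distance $K\sigma_{j,c}(x)$ of $|\ell_j(x)|$. Over the choice of $\bs\alpha_j$ this has probability at most $4K\phi_{j,c}$. To see this, let $v=K\sigma_{j,c}/|\ell_j|$. The bound is trivial if $v>1/2$, and otherwise the probability is at most $\log\frac{1+v}{1-v}\le4v$.

So the number of unstable gates is a sum of independent indicators with mean at most $4K\Phi_c/L$. If $\Phi_c\le4TL$, it exceeds $100KT$ with probability at most $2^{-r}$, by the Chernoff bound. If $\Phi_c>4TL$, then $c\in\calP$ has probability at most $e^{-T}$, by \eqref{eq:chernoff}.

Call $x=(y,z)$ \emph{calm} if the rule does not fail, $c\in\calP$, $z$ lies in a tile, and at most $100KT$ gates are unstable. We have shown that the inputs with $c\in\calP$ that are not calm contribute $O(2^{-r})$.

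Now fix all the coins and $y$. We count the outcomes of the calm inputs $(y,z)$. Group these inputs by the lists $(J_\lambda)_\lambda$, by the tile that contains $z$, and by the sums $W_j\cdot z$ for $j\in\bigcup_\lambda J_\lambda$. There are at most $2^{2T^2}$ groups. Choose one member $(y,z_0)$ of each group. By \eqref{eq:tile}, if $j\in\bs Q$ is stable at $(y,z_0)$, then $u_j$ is constant on the group. Subdivide the group by the values $W_j\cdot z$ of the gates that are unstable at $(y,z_0)$.

Within one of the resulting classes, all $u_j$ with $j\in\bs Q$ are constant. So are the labels of all cells that are not strictly inside $c$. The rule does not visit any cell strictly inside $c$, so all inputs in the class have the same outcome. The number of outcomes is therefore at most
\[
2^{2T^2+100KT(B+1)}\le2^{-r}/\rho .
\]
Hence the calm inputs $(y,z)$ whose fiber has measure less than $\rho$ occupy at most a $2^{-r}$ fraction of $\pmo^c$.
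\end{proof}

\section{The Generator}\label{sec:gen}

Let $s=\tO(L)$ be large enough for the analysis below, and take $\Nis$ and $\Samp$ from Facts~\ref{fact:nisan} and~\ref{fact:samp}. The generator makes the following independent choices:
\begin{enumerate}
\item an output $\bs a$ of the generator of \cite{GOWZ10} that $(\eps/L^2)$-fools all functions of two halfspaces, with seed length $O(\Lambda^2)$;
\item a uniform seed $\bs u$ for $\Nis$;
\item for each level $\lambda$, a uniform string $\bs X_\lambda\in\zo^{4s'}$;
\item for each level, a $2L$-wise independent family of uniform second arguments $\bs Y_c$ for $\Samp$, one for each cell $c$ of the level.
\end{enumerate}
The \emph{layer} $\bs v_\lambda\in\pmo^n$ agrees on each cell $c$ of level $\lambda$ with $\Nis(\Samp(\bs X_\lambda,\bs Y_c))$. The output is
\[
\bs G=\bs a\odot\Nis(\bs u)\odot\bigodot_\lambda\bs v_\lambda .
\]
With the usual polynomial construction, each family $(\bs Y_c)$ costs $O(L\log(ns'/\eta))$ bits. So the generator is explicit and has seed length $\tO(L)$.

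\begin{lemma}\label{lem:round}
Any $m\le L^{3/2}$ halfspaces can be replaced by halfspaces with admissible forms, each on the same variables as the original, so that some value changes with probability at most $\eps$ under the uniform distribution and at most $2\eps$ under $\bs G$.
\end{lemma}

\begin{proof}
Apply Fact~\ref{fact:weights} to each halfspace, on its own variables, with error $\eps/L^2$. Double the weights and choose a suitable odd threshold. The resulting forms are admissible. The event that a halfspace differs from its replacement is a function of two halfspaces. It remains one after any fixed change of signs. So $\bs a$ fools it, and hence so does $\bs G$. Now take a union bound.
\end{proof}

\section{Analyzing the Generator}\label{sec:analysis}

\subsection{Short descriptions}

We need only the following property of the circuit.

\begin{definition}\label{def:comp}
A function $f:\pmo^n\to\zo$ is \emph{compressible} with respect to $h_1,\dots,h_m$ if every cell $c$ has a family $\calC_c$ of $2^{\tO(L)}$ simple subsets of $\pmo^c$ with the following property. Suppose that $\Theta\subseteq\pmo^c$, and that at most $N$ of the $h_j$ are nonconstant on $\{y\}\times\Theta$. Then there is $D\in\calC_c$ such that $f(y,z)=1$ for all $z\in D\cap\Theta$, and
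\[
\mu\{z\in\Theta\setminus D:f(y,z)=1\}\le\eta.
\]
\end{definition}

The rounding of thresholds to quantiles in the next proof is the monotone trick of Meka and Zuckerman \cite{MZ13}.

\begin{lemma}\label{lem:comp}
If $d\le L$, every $(m,d)$-circuit with first layer $h_1,\dots,h_m$ is compressible.
\end{lemma}

\begin{proof}
We describe $D$ with $\tO(L)$ bits. Record the set $\Gamma$ of nonconstant gates, and the integers $W_j\cdot y$ for $j\in\Gamma$. This specifies $h_j(y,\cdot)$ on all of $\pmo^c$ for $j\in\Gamma$. On $\{y\}\times\Theta$ we have
\[
g_i=\Ind{\sum_{j\in\Gamma}a_{ij}h_j+\sum_{i'<i}b_{ii'}g_{i'}\ge t_i},
\]
where $a_{ij}$ and $b_{ii'}$ are the weights of the circuit, and only the real number $t_i$ is unknown.

We define functions $\tilde g_1,\dots,\tilde g_d$ on $\pmo^c$ in turn. Substitute $\tilde g_1,\dots,\tilde g_{i-1}$ into the formula for $g_i$. As $t_i$ varies, the accepted sets form a chain that depends only on what has been recorded so far. Group the members $Z$ of this chain by the value of $\lfloor d\mu(Z)/\eta\rfloor$, and record the group that corresponds to the true $t_i$. Let $Z_i^-\subseteq Z_i^+$ be its smallest and largest members, and let $\tilde g_i$ be the indicator of $Z_i^-$.

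The set $\Delta=\bigcup_i(Z_i^+\setminus Z_i^-)$ has measure at most $\eta$. By induction on $i$, we have $g_i=\tilde g_i$ on $\Theta\setminus\Delta$. So we may take $D=\{z\notin\Delta:F(\tilde g_1,\dots,\tilde g_d)=1\}$. Membership in $D$ depends only on the sums $W_j\cdot z$ for $j\in\Gamma$, so $D$ is simple. The groups cost $O(d\log(d/\eta))=\tO(L)$ bits.
\end{proof}

\subsection{The hybrid argument}

\begin{theorem}\label{thm:hybrid}
If $f$ is compressible with respect to $m\le L^{3/2}$ halfspaces with admissible forms, then $\Pr[f(\bs G)=1]\ge\Pr[f(\bs x)=1]-3\eps$ for uniform $\bs x$.
\end{theorem}

\begin{proof}
Fix the coins as in Theorem~\ref{thm:part}. Fix an outcome $\pi$, and write $E=E_\pi$ and $E_1=E\cap f^{-1}(1)$. List the cells of $\calP$ as $c_1,\dots,c_q$, in order of nonincreasing length. Let $\bs x^{(i)}$ be $\bs G$ with the cells $c_1,\dots,c_i$ overwritten by fresh uniform bits. Then $\bs x^{(0)}=\bs G$, and $\bs x^{(q)}$ is uniform. We compare $\bs x^{(i-1)}$ with $\bs x^{(i)}$. Let $c=c_i$, let $\lambda$ be its level, and let $\bs y$ be the common part of the two hybrids outside $c$.

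\emph{Step 1: the sampler is good for a small family of sets.} Let $\calF$ consist of all sets $E^y\cap\Theta\cap D$, where $y$ is arbitrary, $\Theta$ is a tile of $c$, and $D\in\calC_c$. By Lemma~\ref{lem:digest}, $|\calF|=2^{\tO(L)}$. Each $Z\in\calF$ is a simple set with the $m$ simple sets $Z_j$ of one piece removed, and their measures add up to at most $\eta$. So for every fixed $v\in\pmo^c$ and a uniform seed $\bs u'$, Fact~\ref{fact:nisan} gives
\[
\Pr[v\odot\Nis(\bs u')_c\in Z]\ge\mu(Z)-\eta-(m+1)2^{-s}\ge\mu(Z)-2\eta .
\]
The part of $\bs x^{(i-1)}$ in $c$ is $\bs z=\bs v\odot\Nis(\Samp(\bs X_\lambda,\bs Y_c))_c$. Here $\bs v$ is the product of the other factors of $\bs G$, so it is independent of $\bs X_\lambda$ and $\bs Y_c$. By Fact~\ref{fact:samp}, except with probability $|\calF|2^{-s}$ over $\bs v$ and $\bs X_\lambda$,
\begin{equation}\label{eq:good}
\Pr_{\bs Y_c}[\bs z\in Z]\ge\mu(Z)-3\eta\qquad\text{for all }Z\in\calF .
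\end{equation}

\emph{Step 2: the seed of the cell is fresh.} A cell of level $\lambda$ that is not visited in $\pi$ lies inside a longer cell of $\calP$, which has already been overwritten. So among the seeds $\bs Y_{c'}$ of level $\lambda$, the string $\bs y$ depends only on those of visited cells other than $c$. At most $2L$ cells of this level are visited, and their seeds are independent. Therefore $\bs Y_c$ is uniform given $\bs y$, $\bs v$ and $\bs X_\lambda$.

\emph{Step 3: the loss on one fiber.} Fix $\bs y=y$, and fix $\bs v,\bs X_\lambda$ satisfying \eqref{eq:good}. Call a tile $\Theta$ \emph{useful} if it contains some $z\in E^y$ with $\pen_{\pi,c}(y,z)<1$. Then fewer than $N$ gates are nonconstant on $\{y\}\times\Theta$. Take $D$ from Definition~\ref{def:comp} and apply \eqref{eq:good} to $E^y\cap\Theta\cap D$. This gives
\[
\Pr[\bs z\in E_1^y\cap\Theta]\ge\mu(E_1^y\cap\Theta)-4\eta .
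\]
We sum this over the useful tiles. If there is any useful tile, then $\mu(E^y)\ge\rho$, so the errors add up to at most $4\eta2^{T^2}\le2^{-r}\rho\le2^{-r}\mu(E^y)$. Every point of $E^y$ outside the useful tiles has penalty at least $1$. Hence
\[
\Pr[\bs z\in E_1^y]\ge\mu(E_1^y)-\mathrm{loss}(y),\qquad\text{where}\quad \mathrm{loss}(y)=2^{-r}\mu(E^y)+\E_{\bs z'}[\pen_{\pi,c}(y,\bs z')]
\]
and $\bs z'$ is uniform on $\pmo^c$.

\emph{Step 4: the loss may be averaged under the uniform distribution.} The term $2^{-r}\mu(E^y)$, and the averages of the first two terms of the penalty, are $[0,1]$-valued functions of the digest of $y$. The average of the third term is
\[
N^{-r}\sum_{j_1,\dots,j_r}\Pr_{\bs z'}\bigl[\bs z'\in E^y\text{ and }j_1,\dots,j_r\text{ are near at }(y,\bs z')\bigr].
\]
Each summand is determined by the digest and the $r$ sums $W_{j_a}\cdot y$. So $\mathrm{loss}$ is a sum of $m^r+3$ functions with values in $[0,1]$ and space $\tO(L)$.

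Fix all the randomness except $\bs u$. Each coordinate of $\bs y$ is then either a constant or a fixed sign times the corresponding coordinate of $\Nis(\bs u)$. So replacing $\Nis(\bs u)$ by a uniform string changes $\E[\mathrm{loss}(\bs y)]$ by at most $(m^r+3)2^{-s}$. After this replacement $\bs y$ is uniform.

The four steps show that, for uniform $\bs x$,
\[
\Pr[\bs x^{(i-1)}\in E_1]\ge\Pr[\bs x^{(i)}\in E_1]-2^{-r}\mu(E)-\E[\pen_{\pi,c}(\bs x)]-(|\calF|+m^r+3)2^{-s}.
\]
Sum this over $i\le q\le n$ and over all outcomes $\pi$. The sets $E_\pi$ are disjoint and cover all the inputs on which the rule does not fail. So \eqref{eq:part} yields
\[
\Pr[f(\bs G)=1]\ge\Pr[f(\bs x)=1]-\eps-n2^{-r}-2^{\tO(L)}\cdot2^{-s}.
\]
The bounds on the number of outcomes, on $|\calF|$, and on the space of the functions above do not depend on $s$. So we can choose $s=\tO(L)$ to exceed those space bounds and to make the last term at most $\eps$. Since $n2^{-r}\le\eps$, the theorem follows.
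\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gates}]
Pad $n$ to a power of two, and let $L$ be the least power of two that is at least $m^{2/3}+d$. If $L>n$, use the identity map. Otherwise make the first layer admissible by Lemma~\ref{lem:round}. The resulting circuit and its negation are compressible by Lemma~\ref{lem:comp}. Applying Theorem~\ref{thm:hybrid} to both, we find that $\bs G$ fools the original circuit with error $6\eps$. Replace $\eps$ by $\eps/6$.
\end{proof}

\section{Circuits with few wires}\label{sec:wires}

A circuit with few wires may have many gates of small fan-in. We hash the variables so that most of these gates have constant degree within each cell.

\begin{proof}[Proof of Theorem~\ref{thm:wires}]
We may assume that $n$ is a large power of two. Let $L$ be the least power of two that is at least $n^{1-\delta/10}$, and put
\[
t=\lceil2/\delta\rceil,\qquad q=\log(4L),\qquad b=2n/L+q .
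\]
Since $t\delta/10\le1/4$, we have $(b+1)^t\le L$. Choose a $q$-wise independent hash function $\bs\chi:[n]\to[L]$. Run the generator of Section~\ref{sec:gen} on the $Ln$ positions $[L]\times[n]$, ordered so that the top cells are the sets $\{i\}\times[n]$. Read variable $i$ from position $(\bs\chi(i),i)$, and discard the other positions.

Call a first-layer gate \emph{scattered} if no top cell receives $t$ of its variables. A gate of fan-in $w$ fails to be scattered with probability at most
\[
\min(1,w^t/L^{t-1})\le w/L^{1-1/t}.
\]
By Markov's inequality, with probability at least $3/4$ the number of gates that are not scattered is at most $4n^{5/2-\delta}/L^{1-1/t}$. This is at most $L^{3/2}$, because $L^{5/2-1/t}\ge n^{5/2-3\delta/4}$. A given top cell receives at least $b$ variables with probability at most $\binom nqL^{-q}/\binom bq\le2^{-q}$. So with probability at least $1/2$, there are at most $L^{3/2}$ gates that are not scattered and every top cell has at most $b$ variables. Call such a hash function \emph{good}.

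Fix a good hash function. Let $h_1,\dots,h_m$ be the gates that are not scattered, made admissible by Lemma~\ref{lem:round}. The circuit has become
\[
f=\Ind{p(x)+\sum_ja_jh_j(x)\ge0},
\]
where $p$ collects the scattered gates, the direct input wires and the threshold. Once the variables outside a cell $c$ are fixed, $p$ is a polynomial of degree less than $t$ in at most $b$ variables. These polynomials form a space of dimension $e\le(b+1)^{t-1}$.

We check that $f$ is compressible. Record $\Gamma$ and the sums $W_j\cdot y$ as in Lemma~\ref{lem:comp}. On $\Theta$, the function $f(y,\cdot)$ equals $\Ind{p'+\sum_{j\in\Gamma}a_jh_j(y,\cdot)\ge0}$ for some $p'$ in this space. The space contains the constants, so we may perturb $p'$ to make all the inequalities strict. The possible functions then correspond to regions cut out of an $e$-dimensional space by at most $2^b$ hyperplanes. There are at most $(2^b+1)^e\le2^L$ such regions. Each of these functions depends on at most $b$ variables, so its level sets are simple. Thus $f$ and $1-f$ are compressible, and Theorem~\ref{thm:hybrid} gives error $6\eps$ for every good hash function.

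Finally, take the coordinatewise product of $\lceil\log(1/\eps)\rceil$ independent copies of this generator, each with its own hash function. Changing the signs of variables does not affect which hash functions are good. Except with probability $\eps$, some copy has a good one, and we apply the argument above after fixing the other copies. The total error is $7\eps$, and the seed length is $L\cdot\polylog(n/\eps)$.
\end{proof}

\section{Other distributions and average-case hardness}\label{sec:apps}

\begin{proof}[Proof of Corollary~\ref{cor:gauss}]
Replace each coordinate by a linear form in fresh uniform signs, whose distribution function is within $\eps/(4n(m+1))$ of the true one. For a Gaussian, use a normalized sum of $\poly(mn/\eps)$ signs and the Berry--Esseen theorem. For $[-1,1]$, use a truncated binary expansion. As a function of one coordinate, an $(m,d)$-circuit is the indicator of at most $m+1$ intervals. So replacing the coordinates one at a time changes its acceptance probability by at most $\eps/2$ in total. The result is an $(m,d)$-circuit on $\poly(mn/\eps)$ signs, and Theorem~\ref{thm:gates} applies.
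\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hard}]
Let $G$ be the coordinatewise product of independent copies of the generators in Theorems~\ref{thm:gates} and~\ref{thm:wires}, with $m=2n^{3/2-\delta}$, $d=1$ and $\eps=2^{-n^\beta}$. For small $\beta=\Omega(\delta)$ and large $n$, its seed length is at most $n/2$. It fools both classes, since they are closed under changes of sign. Let $H$ be the image of $G$, which is in $\mathsf{NP}$. Sample an input from $G$ with probability $1/2$, and uniformly otherwise. A circuit $f$ in either class agrees with $H$ with probability at most
\[
\tfrac12\Pr[f(G(\bs u))=1]+\tfrac12\bigl(\Pr[f(\bs x)=0]+2^{-n/2}\bigr)\le\tfrac12+\eps .
\]
If $H$ is the majority of an odd number $t$ of such circuits, then one of them agrees with $H$ with probability at least $1/2+1/(2t)$. So $t\ge1/(2\eps)$.
\end{proof}

\begin{thebibliography}{KKLMO20}

\bibitem[CSS18]{CSS18} R.~Chen, R.~Santhanam, and S.~Srinivasan. Average-case lower bounds and satisfiability algorithms for small threshold circuits. \emph{Theory of Computing}, 14, 2018.

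\bibitem[CTW26]{CTW26} L.~Chen, A.~Tal, and Y.~Wang. Super-quadratic lower bounds for depth-2 linear threshold circuits, 2026.

\bibitem[DDFS14]{DDFS14} A.~De, I.~Diakonikolas, V.~Feldman, and R.~Servedio. Nearly optimal solutions for the Chow parameters problem and low-weight approximation of halfspaces. \emph{J. ACM}, 61(2), 2014.

\bibitem[DGJSV10]{DGJSV10} I.~Diakonikolas, P.~Gopalan, R.~Jaiswal, R.~Servedio, and E.~Viola. Bounded independence fools halfspaces. \emph{SIAM J. Comput.}, 39(8), 2010.

\bibitem[FKL+01]{FKL01} J.~Forster, M.~Krause, S.~Lokam, R.~Mubarakzjanov, N.~Schmitt, and H.-U. Simon. Relations between communication complexity, linear arrangements, and computational complexity. In \emph{FSTTCS}, 2001.

\bibitem[GKM18]{GKM18} P.~Gopalan, D.~Kane, and R.~Meka. Pseudorandomness via the discrete Fourier transform. \emph{SIAM J. Comput.}, 47(6), 2018.

\bibitem[GOWZ10]{GOWZ10} P.~Gopalan, R.~O'Donnell, Y.~Wu, and D.~Zuckerman. Fooling functions of halfspaces under product distributions. In \emph{CCC}, 2010. arXiv:1001.1593.

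\bibitem[GUV09]{GUV09} V.~Guruswami, C.~Umans, and S.~Vadhan. Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes. \emph{J. ACM}, 56(4), 2009.

\bibitem[HHTT21]{HHTT21} P.~Hatami, W.~Hoza, A.~Tal, and R.~Tell. Fooling constant-depth threshold circuits. In \emph{FOCS}, 2021.

\bibitem[HKM12]{HKM12} P.~Harsha, A.~Klivans, and R.~Meka. An invariance principle for polytopes. \emph{J. ACM}, 59(6), 2012.

\bibitem[HMP+93]{HMP93} A.~Hajnal, W.~Maass, P.~Pudl\'ak, M.~Szegedy, and G.~Tur\'an. Threshold circuits of bounded depth. \emph{J. Comput. Syst. Sci.}, 46, 1993.

\bibitem[IMZ19]{IMZ19} R.~Impagliazzo, R.~Meka, and D.~Zuckerman. Pseudorandomness from shrinkage. \emph{J. ACM}, 66(2), 2019.

\bibitem[KKLMO20]{KKLMO20} V.~Kabanets, S.~Koroth, Z.~Lu, D.~Myrisiotis, and I.~Oliveira. Algorithms and lower bounds for De Morgan formulas of low-communication leaf gates. In \emph{CCC}, 2020.

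\bibitem[KW16]{KW16} D.~Kane and R.~Williams. Super-linear gate and super-quadratic wire lower bounds for depth-two and depth-three threshold circuits. In \emph{STOC}, 2016. arXiv:1511.07860.

\bibitem[MZ13]{MZ13} R.~Meka and D.~Zuckerman. Pseudorandom generators for polynomial threshold functions. \emph{SIAM J. Comput.}, 42(3), 2013.

\bibitem[Nis92]{Nis92} N.~Nisan. Pseudorandom generators for space-bounded computation. \emph{Combinatorica}, 12(4), 1992.

\bibitem[NZ96]{NZ96} N.~Nisan and D.~Zuckerman. Randomness is linear in space. \emph{J. Comput. Syst. Sci.}, 52(1), 1996.

\bibitem[OST22]{OST22} R.~O'Donnell, R.~Servedio, and L.-Y. Tan. Fooling polytopes. \emph{J. ACM}, 69(2), 2022. arXiv:1808.04035.

\bibitem[QYZZ26]{QYZZ26} M.~Qin, P.~Yao, M.~Zhao, and H.~Zhou. Fooling thresholds of halfspaces. arXiv:2609.21329, 2026.

\bibitem[Rog61]{Rog61} B.~A. Rogozin. An estimate for concentration functions. \emph{Theory Probab. Appl.}, 6, 1961.

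\bibitem[RV13]{RV13} M.~Rudelson and R.~Vershynin. Hanson--Wright inequality and sub-gaussian concentration. \emph{Electron. Commun. Probab.}, 18, 2013.

\bibitem[SZ99]{SZ99} M.~Saks and S.~Zhou. $\mathrm{BP_HSPACE}(S)\subseteq\mathrm{DSPACE}(S^{3/2})$. \emph{J. Comput. Syst. Sci.}, 58(2), 1999.

\bibitem[Tom26]{Tom26} T.~S. Tomar. Lower bounds for inner product and Kronecker powers: composite moduli, threshold gates, and linear circuits of every depth. arXiv:2612.00720, 2026.

\bibitem[Zuc97]{Zuc97} D.~Zuckerman. Randomness-optimal oblivious sampling. \emph{Random Structures and Algorithms}, 11(4), 1997.

\end{thebibliography}

\end{document}
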